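# Lifting polarised abelian varieties with prescribed polarisation type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the types of all the characteristic zero lifts of a polarised abelian variety in characteristic $p$, as well as the irreducible components of the mod $p$ moduli stack on which it lies. There is no restriction on $p$, the dimension or the degree. Both answers are Littlewood–Richardson conditions. We first treat the components, and then pass to characteristic zero by computing the reduction, as a cycle, of the moduli stack of each type.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p$, and let $(X,\lambda)$ be an abelian variety of dimension $g$ over $k$ with a polarisation of degree $d^2$. In characteristic zero, a polarisation of this degree has a *type* $(d_1,\dots,d_g)$: its kernel is $\bigoplus(\mathbf Z/d_i)^2$, with $d_1\mid\dots\mid d_g$. Write $\mathcal A_{g,d}$ for the moduli stack of polarised abelian varieties of this dimension and degree. Work of Mumford, Norman–Oort and de Jong gives the following.

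**Theorem 1.1** ([Mum], [NO], [dJ]). *Every $(X,\lambda)$ lifts to characteristic zero. The stack $\mathcal A_{g,d}\otimes\mathbf F_p$ is equidimensional of dimension $g(g+1)/2$, its ordinary locus is dense, and its irreducible components are in bijection with the types.*

The prime-to-$p$ part of the type is constant in families, so we fix it. We record the $p$-part as a partition of $v_p(d)$ with at most $g$ parts, which we again call the type. The component $\mathcal Z_\varepsilon$ labelled by $\varepsilon$ is the closure of the ordinary locus on which the $p$-part of $(\ker\lambda)(k)$ is $\bigoplus\mathbf Z/p^{\varepsilon_i}$.

When $p^2\mid d$, one point can lie on several components and can have lifts of several types. The purpose of this paper is to say exactly which components and which types occur.

The answer depends on two partitions. Define $\alpha$ by requiring that the $p$-part of $(\ker\lambda)(k)$ be $\bigoplus\mathbf Z/p^{\alpha_i}$. Define $\tau$ by requiring that the Dieudonné module of the local-local part of $\ker\lambda$ be $\bigoplus(W(k)/p^{\tau_i})^2$ as a $W(k)$-module. Put
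$$\alpha^{\mathrm o}=(\alpha_1,\alpha_3,\dots),\qquad \alpha^{\mathrm e}=(\alpha_2,\alpha_4,\dots).$$
We write $s_\alpha$ for a Schur function and $h_\tau$ for a product of complete symmetric functions. (See Section 2 for our notation.)

**Theorem 1.2.**

1. *$(X,\lambda)$ lies on $\mathcal Z_\varepsilon$ if and only if $s_\varepsilon$ occurs in $s_\alpha h_\tau$.*
2. *$(X,\lambda)$ has a lift of type $\delta$ if and only if $s_\delta$ occurs in $s_{\alpha^{\mathrm o}}s_{\alpha^{\mathrm e}}h_\tau$.*

**Corollary 1.3.** *The pair $(X,\lambda)$ has a lift with polarisation of type $(1,\dots,1,d)$ if and only if the group $(\ker\lambda)(k)$ is generated by two elements. If $X$ has $p$-rank zero, then $(X,\lambda)$ has a lift of type $\delta$ if and only if $\delta$ dominates $\tau$.*

For example, let $\lambda$ be $p$ times a principal polarisation on a threefold $X$. There are always lifts of types $(p,p,p)$ and $(1,p,p^2)$. There is a lift of type $(1,1,p^3)$ exactly when $X$ is not ordinary.

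The closest earlier work is [dJ], which stratifies $\mathcal A_{g,d}$ by the invariant $\kappa=\alpha\cup\tau$. We regard two facts as known from [NO] and [dJ], although we include proofs: $\kappa$ can only decrease under specialisation, and one can deform to the ordinary locus without changing $\kappa$. These give one component and one type of lift, and a necessary condition on the others. The example shows that $\kappa$ does not determine the answer. The local models of [Gör] describe the moduli of type $\delta$ when $\delta_1-\delta_g\le1$, and the behaviour of types and exponents in families is discussed in [ACM]. As far as we know, no general criterion was available for either question.

We deduce the second part of Theorem 1.2 from the first by means of the following result. Let $\mathcal A^\delta$ be the closure over $\mathbf Z_p$ of the characteristic zero locus of type $\delta$.

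**Theorem 1.4.** *There is an equality of cycles*
$$[\mathcal A^\delta_{\mathbf F_p}]=\sum_\varepsilon m(\delta,\varepsilon)\,[\mathcal Z_\varepsilon],$$
*where $m(\delta,\varepsilon)$ is the explicit count of alternating matrices defined in Section 5. Moreover $m(\delta,\varepsilon)\ne0$ if and only if the Littlewood–Richardson coefficient $c^\delta_{\varepsilon^{\mathrm o}\varepsilon^{\mathrm e}}$ is nonzero.*

We compute this cycle on a dense open substack, and it then controls the deformation rings at all points. The same technique is applied to stacks of Galois representations in [CEGS]. The nonvanishing criterion rests on a theorem of Fomin–Fulton–Li–Poon [FFLP], which we use in the way that Chenciner and Jiménez-Pérez [CJ] use it for Hermitian matrices.

The proof of Theorem 1.2(1), in Section 4, does not use equations for the deformation space. Suppose that the local-local part of $X[p^\infty]$ has been deformed so as to become ordinary. The étale points that appear all specialise to zero, and this lets us glue them to the original étale part by an arbitrary extension. The problem is thereby reduced to $p$-rank zero. There we pass to a generisation of $p$-rank exactly one with the same $\kappa$, and conclude by induction on the dimension.

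## 2. Notation and conventions

*Partitions.* We write $\ell(\alpha)$ for the number of nonzero parts of $\alpha$, $\alpha^*$ for the transpose, and $\alpha\cup\beta$ for the union of the multisets of parts. The dominance order on partitions of equal size is $\unrhd$. We set $A_\alpha=\bigoplus\mathbf Z/p^{\alpha_i}$ and $h_\tau=\prod s_{(\tau_i)}$. For a symmetric function $F$, let $\operatorname{Supp}F$ be the set of $\gamma$ such that $s_\gamma$ occurs in $F$. Then
$$\operatorname{Supp}h_\tau=\{\beta:\beta\unrhd\tau\}.$$
By Pieri's rule, $\gamma\in\operatorname{Supp}(s_\alpha s_{(a)})$ if and only if $\gamma/\alpha$ is a horizontal strip of size $a$.

The theorem of Green and Klein ([Kle]; see also [Ful]) says that $A_\gamma$ is an extension of $A_\alpha$ by $A_\beta$ if and only if $c^\gamma_{\alpha\beta}\neq0$. Hence $\gamma\in\operatorname{Supp}(s_{\beta^1}\cdots s_{\beta^r})$ if and only if $A_\gamma$ has a filtration with graded pieces $A_{\beta^i}$, in any prescribed order.

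If $D_1,D_2$ are injective maps between finite free $\mathbf Z_p$-modules, then every extension of $\operatorname{coker}D_1$ by $\operatorname{coker}D_2$ is the cokernel of $\left(\begin{smallmatrix}D_1&0\\ \nu&D_2\end{smallmatrix}\right)$ for some $\nu$.

*Symplectic modules.* A symplectic module is a finite abelian $p$-group with a perfect alternating pairing. As a group it is $A_\delta^2$ for a unique $\delta$, its *type*. A subgroup $L$ is *Lagrangian* if $L=L^\perp$.

*$p$-divisible groups.* A polarisation of a $p$-divisible group $G$ is an isogeny $\lambda:G\to G^t$ with $\lambda^t=-\lambda$. Over an algebraically closed field $k$ of characteristic $p$ we write $W=W(k)$, with Frobenius $\sigma$, and $T_pG=\varprojlim G[p^n](k)$. We have $G=G^{\mathrm{et}}\times G^{\mathrm{ll}}\times G^{\mathrm m}$, and $\lambda$ is the product of polarisations on $G^{\mathrm{et}}\times G^{\mathrm m}$ and on the local-local part $G^{\mathrm{ll}}$.

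The Dieudonné module $M$ of $G$ carries an alternating $W$-valued form $\psi$ with $\psi(Fx,Fy)=p\,\sigma\psi(x,y)$. Its elementary divisors are $p^{\kappa_1},p^{\kappa_1},p^{\kappa_2},p^{\kappa_2},\dots$ for a partition $\kappa(G)$, the *crystalline type*. We put $\tau(G)=\kappa(G^{\mathrm{ll}})$, and define $\alpha(G)$ by
$$\operatorname{coker}(\lambda:T_pG\to T_pG^t)\cong A_{\alpha(G)}.$$
Then $\kappa=\alpha\cup\tau$. If $G$ has dimension $g$ and $p$-rank $f$, then $\ell(\alpha)\le f$ and $\ell(\tau)\le g-f$.

Let $C$ be an algebraic closure of $k((t))$. We write $\Sigma(G,\lambda)$ for the set of partitions $\alpha(\mathcal G_C)$, where $\mathcal G$ runs over the polarised deformations of $(G,\lambda)$ over $k[[t]]$ with ordinary generic fibre.

*Displays.* Over any $\mathbf F_p$-algebra there is a functor from $p$-divisible groups to displays, compatible with base change and duality. It gives the Dieudonné module over a perfect field, and it restricts to an equivalence between formal $p$-divisible groups and nilpotent displays [Zin], [Lau].

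## 3. Moduli stacks of polarised abelian varieties

Let $\mathcal A$ be the open and closed substack of $\mathcal A_{g,d}\otimes\mathbf Z_p$ with a fixed prime-to-$p$ type. It is a Deligne–Mumford stack of finite type. In this section we collect the properties of $\mathcal A$ that we need. The following theorem combines [NO, Thms. 3.1, 4.1] and [Oor, Lem. 1.6].

**Theorem 3.1.**

1. *$\mathcal A_{\mathbf F_p}$ is equidimensional of dimension $g(g+1)/2$. For $0\le f\le g$, the locus of $p$-rank at most $f$ has pure codimension $g-f$.*
2. *On an irreducible closed substack of $\mathcal A_{\mathbf F_p}$, the locus where the $p$-rank is smaller than its generic value is empty or of pure codimension one.*

The invariant $\alpha$ is locally constant on the ordinary locus. We let $\mathcal Z_\varepsilon$ be the reduced closure of the part of that locus where $\alpha=\varepsilon$. It is a union of irreducible components; we will not use its irreducibility.

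The generic fibre of $\mathcal A$ is smooth of dimension $g(g+1)/2$, and the type is locally constant on it. We let $\mathcal A^\delta$ be the scheme-theoretic closure of the part of type $\delta$. A *lift* of $x\in\mathcal A(k)$ is a deformation over the ring of integers of a finite extension of $W[1/p]$. Since $\mathcal A^\delta$ is flat over $\mathbf Z_p$, the point $x$ has a lift of type $\delta$ if and only if $x\in\mathcal A^\delta(k)$.

**Lemma 3.2.** *A point $x=(X,\lambda)\in\mathcal A(k)$ lies on $\mathcal Z_\varepsilon$ if and only if $\varepsilon\in\Sigma(X[p^\infty],\lambda)$.*

*Proof.* The point $x$ is in the closure of an open substack of $\mathcal A_k$ if and only if some $k[[t]]$-point specialising to $x$ has its generic point in that substack. By the theorem of Serre–Tate and Grothendieck's algebraisation theorem, the $k[[t]]$-points specialising to $x$ correspond to polarised deformations of $X[p^\infty]$. ∎

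**Lemma 3.3.** *Every polarised $p$-divisible group over $k$ comes from a polarised abelian variety.*

*Proof.* Its Newton polygon is symmetric, so it is that of an abelian variety $X_0$ [Tat]. After an isogeny, $X_0$ has a principal polarisation. Polarised isocrystals over $k$ are classified by their Newton polygons [Kot]. So the given polarised Dieudonné module is a lattice in the polarised isocrystal of $X_0$, and corresponds to a $p$-power quasi-isogeny $X\to X_0$. The pullback of the principal polarisation is integral on every $\ell$-divisible group of $X$, including for $\ell=p$. It is therefore a polarisation. ∎

**Lemma 3.4.** *Let $\mathcal G$ be a polarised deformation of $G$ over $k[[t]]$.*

1. *We have $\kappa(\mathcal G_C)\unrhd\kappa(G)$.*
2. *There is a polarised deformation $\mathcal G'$ of $G^{\mathrm{ll}}$, which is a subquotient of $\mathcal G$, such that $A_{\alpha(\mathcal G_C)}$ is an extension of $A_{\alpha(G)}$ by $A_{\alpha(\mathcal G'_C)}$. If the two fibres of $\mathcal G$ have the same $p$-rank, then they have the same $\alpha$.*

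*Proof.* For (1), consider the matrix over $W(k[[t]])$ of the polarisation on the display. Suppose that its $j\times j$ minors are divisible by $p^c$ in $W(C)$. Then their first $c$ Witt components vanish, so their images in $W(k)$ are divisible by $p^c$. Thus the sum of the $j$ smallest exponents of the elementary divisors can only increase under specialisation. The sum of all the exponents is constant, and (1) follows.

For (2), let $\mathcal G^0$ be the connected part of $\mathcal G$, and let $\mathcal G^{\mathrm m}\subset\mathcal G^0$ be the dual of the étale quotient of $\mathcal G^t$. The polarisation induces one on $\mathcal G'=\mathcal G^0/\mathcal G^{\mathrm m}$. It maps the exact sequence
$$0\to T_p\mathcal G'_C\to T_p\mathcal G_C\to T_pG\to0$$
injectively to the corresponding sequence for $\mathcal G^t$, and we apply the snake lemma. If the $p$-ranks agree, then $T_p\mathcal G'_C=0$. ∎

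Every specialisation in $\mathcal A_{\mathbf F_p}$ is realised over $k[[t]]$ for some algebraically closed $k$, so Lemma 3.4 applies to it.

**Lemma 3.5.** *Suppose that $x\in\mathcal Z_{\kappa(x)}$ has $p$-rank at most $f$, where $f\le g$. Then $x$ has a generisation $y$ of $p$-rank $f$ with $\kappa(y)=\kappa(x)$, whose closure has codimension $g-f$ in $\mathcal A_{\mathbf F_p}$.*

*Proof.* Let $Y_0$ be an irreducible component of $\mathcal Z_{\kappa(x)}$ through $x$. Suppose that $j<g-f$, and that $Y_j\subset Y_0$ is irreducible and closed, contains $x$, has codimension $j$, and has generic $p$-rank $g-j$. The $p$-rank drops at $x$. By Theorem 3.1(2), it drops along an irreducible $Y_{j+1}\subset Y_j$ of codimension one containing $x$. By Theorem 3.1(1), the generic $p$-rank on $Y_{j+1}$ is exactly $g-j-1$.

Let $y$ be the generic point of $Y_{g-f}$. The generic point of $Y_0$ has crystalline type $\kappa(x)$, so Lemma 3.4(1) gives $\kappa(x)\unrhd\kappa(y)\unrhd\kappa(x)$. ∎

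## 4. The irreducible components through a point

In this section we compute $\Sigma(G,\lambda)$, which proves Theorem 1.2(1). We begin with the deformation of constant crystalline type mentioned in the introduction.

**Proposition 4.1.** *If $G$ is local-local, then $\tau(G)\in\Sigma(G,\lambda)$.*

*Proof.* Let $(M,F,\psi)$ be the Dieudonné module, and put $L=FM$. By Lemma A.1, $M$ is an orthogonal sum of planes $P$ with $L=\bigoplus(L\cap P)$. Say that $P$ has *level* $a$ if $\psi(P,P)=p^aW$. Say that it has *sign* $+$, $0$ or $-$ according as $P/(L\cap P)$ has length $0$, $1$ or $2$. The level of $L\cap P$ for the form $p^{-1}\psi$ is then $a-1$, $a$ or $a+1$ respectively.

The map $F$ shows that $(M,\psi)$ and $(L,p^{-1}\psi)$ have the same multiset of levels. Counting the levels that are at least $a$, we find as many planes of sign $+$ and level $a$ as of sign $-$ and level $a-1$. We match these in pairs.

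On a matched pair choose a basis with $\psi(e,f)=p^a$ and $\psi(e',f')=p^{a-1}$, so that the corresponding summand of $L$ is $\langle e,f,pe',pf'\rangle$. Define endomorphisms $n',n''$ of $M[1/p]$ by
$$n'(e)=e',\qquad n''(f')=-p^{-1}f$$
on each matched pair, and by zero on the other basis vectors and on the planes of sign $0$. Then $n'M\subset M$ and $n''L\subset L$, and all products of two of $n',n''$ vanish. Writing $[t]$ for the Teichmüller lift, the automorphism
$$w_t=(1+[t]n')(1+[t]n'')$$
preserves $\psi$.

A matched pair is also the orthogonal sum of $\langle e+e',f'\rangle$ and $\langle e,f-pf'\rangle$, and its summand of $w_1L$ is
$$\langle e+e',pf'\rangle\oplus\langle pe,f-pf'\rangle.$$
Hence $M$ is an orthogonal sum of planes $\langle e_i,f_i\rangle$ with $\psi(e_i,f_i)=p^{\tau_i}$ and $w_1L=\bigoplus\langle e_i,pf_i\rangle$.

Let $F^{\mathrm{ord}}$ be the $\sigma$-linear map with $e_i\mapsto e_i$ and $f_i\mapsto pf_i$. Then $u=(w_1F)^{-1}F^{\mathrm{ord}}$ is a linear automorphism of $(M,\psi)$. By Lemma A.2 there is an automorphism $u_t$ over $W(k[t])$ with $u_0=1$ and $u_1=u$. Set
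$$F_t=w_tFu_t.$$
Then $\psi(F_tx,F_ty)=p\,\sigma\psi(x,y)$, and $F_t$ specialises to $F$ at $t=0$ and to $F^{\mathrm{ord}}$ at $t=1$.

We check that this is a polarised display. If $B$ is the matrix of $F$, then that of $F_t$ is
$$(1+[t]n')\,B\,(1+[t]B^{-1}n''B)\,\sigma(u_t).$$
Since $n''L\subset L$, the matrix $B^{-1}n''B$ is integral. So the matrix of $F_t$ is $U\Delta U'$, with $\Delta=\operatorname{diag}(1_g,p\cdot1_g)$ and $U,U'\in\mathrm{GL}_{2g}(W(k[t]))$. After substituting $t^p$ for $t$, the matrix $U'$ lies in the image of $\sigma$. A change of basis then puts the matrix of $F_t$ in the form $\Psi\Delta$ with $\Psi$ invertible, which defines a display.

The identities which say that $\psi$ is a bilinear form of displays can be checked in $W(C)$. There they follow from $\psi(F_tx,F_ty)=p\,\sigma\psi(x,y)$.

Over each $k[t]/t^n$ this display and its dual are nilpotent, because $G$ is local-local. So it comes from a polarised deformation $\mathcal G$ of $G$ over $k[[t]]$. The stable rank of $F_t$ modulo $p$ is $g$ at $t=1$, hence also generically, so $\mathcal G_C$ is ordinary. The form $\psi$ is constant, so $\alpha(\mathcal G_C)=\kappa(\mathcal G_C)=\tau(G)$. ∎

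The next proposition is the gluing construction.

**Proposition 4.2.** *Let $(G,\lambda)$ be a polarised $p$-divisible group over $k$, and put $\alpha=\alpha(G)$. Then*
$$\Sigma(G,\lambda)=\bigcup_{\beta\in\Sigma(G^{\mathrm{ll}},\lambda)}\operatorname{Supp}(s_\alpha s_\beta).$$

*Proof.* The inclusion $\subset$ follows from Lemma 3.4(2) and the Green–Klein theorem.

Conversely, let $(\mathcal G',\lambda')$ be a deformation of $G^{\mathrm{ll}}$ with $\mathcal G'_C$ ordinary and $\alpha(\mathcal G'_C)=\beta$, and suppose that $c^\varepsilon_{\alpha\beta}\ne0$. Put $\mathcal G=G^{\mathrm{et}}\times\mathcal G'\times G^{\mathrm m}$, with the product polarisation $\lambda=\lambda_0\times\lambda'$, where $\lambda_0$ is constant.

A homomorphism $\nu:G^{\mathrm{et}}_C\to(\mathcal G'_C)^t$ is the same as a linear map of Tate modules. So we may choose $\nu$ such that
$$\operatorname{coker}\begin{pmatrix}T_p\lambda_0&0\\ T_p\nu&T_p\lambda'\end{pmatrix}\cong A_\varepsilon.\tag{4.2.1}$$
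Put $u=(\lambda')^{-1}\nu$, and choose $N$ such that $p^Nu:G^{\mathrm{et}}_C\to\mathcal G'_C$ is a homomorphism. We regard $u$ as a quasi-endomorphism of $\mathcal G_C$ with $u^2=0$.

Let $s:G^{\mathrm{et}}[p^N]_C\to\mathcal G'[p^N]_C$ be the restriction of $p^Nu$. After replacing $k((t))$ by a finite extension, $s$ is defined over $k((t))$. Its source is constant and its target is finite, so it extends over $k[[t]]$. Its special fibre is zero because $G^{\mathrm{ll}}$ is connected. Define
$$K=\{(x,y,z)\in G^{\mathrm{et}}[p^N]\times\mathcal G'\times G^{\mathrm m}[p^N]\ :\ p^Ny=s(x)\}.$$
This subgroup of $\mathcal G$ is a $\mathcal G'[p^N]$-torsor over $G^{\mathrm{et}}[p^N]\times G^{\mathrm m}[p^N]$, so it is finite and flat. Its fibres are
$$K_k=G[p^N],\qquad K_C=\ker\bigl(p^N(1-u)\bigr).$$

Let $\pi:\mathcal G\to\mathcal H=\mathcal G/K$ be the quotient, and consider the antisymmetric quasi-isogeny
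$$\mu=p^{2N}(\pi^{-1})^t\lambda\pi^{-1}:\mathcal H\to\mathcal H^t.$$
Multiplication by $p^N$ identifies the special fibre of $(\mathcal H,\mu)$ with $(G,\lambda)$. The map $p^N(1-u)$ identifies $\mathcal H_C$ with $\mathcal G_C$, and identifies $\mu_C$ with
$$(1+u)^t\lambda(1+u)=\lambda+\nu-\nu^t.$$
Here $u^t\lambda u=0$, since it goes from an étale group to a multiplicative group over $C$.

Thus $\mu_C$ is a homomorphism. So is $\mu$: if $p^c\mu$ is a homomorphism, then it kills the generic fibre of the flat group scheme $\mathcal H[p^c]$, and hence all of it. Therefore $(\mathcal H,\mu)$ is a polarised deformation of $(G,\lambda)$ with ordinary generic fibre.

Finally, $\nu^t$ has multiplicative target, so it vanishes on Tate modules. By (4.2.1), $\alpha(\mathcal H_C)=\varepsilon$. ∎

We can now prove the main result of this section. By Lemma 3.2, it gives Theorem 1.2(1).

**Theorem 4.3.** *For every polarised $p$-divisible group over $k$ we have $\Sigma(G,\lambda)=\operatorname{Supp}(s_\alpha h_\tau)$.*

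*Proof.* We argue by induction on $\dim G^{\mathrm{ll}}$, for all algebraically closed fields at once. By Proposition 4.2, the theorem for $G^{\mathrm{ll}}$ implies the theorem for $G$. So we may assume that $G$ is local-local of dimension $g\geq1$. Lemma 3.4(1) gives $\Sigma(G,\lambda)\subset\operatorname{Supp}h_\tau$. If $g=1$, then $\operatorname{Supp}h_\tau=\{\tau\}$, and Proposition 4.1 gives equality.

Suppose that $g\ge2$. By Lemma 3.3, $(G,\lambda)$ comes from a point $x$ of one of the stacks $\mathcal A$. By Proposition 4.1 and Lemma 3.2, $x\in\mathcal Z_\tau$. Lemma 3.5 gives a generisation $y$ of $x$ with $p$-rank one and $\kappa(y)=\tau$. Thus $\alpha(y)=(a)$ for some $a\ge0$, and $(a)\cup\tau(y)=\tau$.

The local-local part at $y$ has dimension $g-1$. By induction, $y\in\mathcal Z_\varepsilon$ for every $\varepsilon$ in
$$\operatorname{Supp}\bigl(s_{(a)}h_{\tau(y)}\bigr)=\operatorname{Supp}h_\tau.$$
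Each $\mathcal Z_\varepsilon$ is closed, so the same is true of $x$. ∎

As an application, we find the dimensions of the intersections of components.

**Corollary 4.4.** *Any two components $\mathcal Z_\varepsilon,\mathcal Z_\eta$ of $\mathcal A_{\mathbf F_p}$ meet. Their intersection has codimension $r=\max_j|\varepsilon^*_j-\eta^*_j|$.*

*Proof.* At a point of the intersection of $p$-rank $f$, Theorem 4.3 and Pieri's rule show that the columns of $\varepsilon/\alpha$ and $\eta/\alpha$ have length at most $\ell(\tau)\le g-f$. So $f\le g-r$, and the codimension is at least $r$ by Theorem 3.1(1).

Conversely, we may assume $r\ge1$. Define $\alpha$ by $\alpha^*_j=\max(\varepsilon^*_j-r,\eta^*_j-r,0)$. Then $\ell(\alpha)\le g-r$, and $\varepsilon/\alpha$ and $\eta/\alpha$ are skew shapes of equal size with columns of length at most $r$. Let $\tau$ be the least partition of this size, in the dominance order, with at most $r$ parts. Each of the two skew Schur functions is nonzero in $r$ variables, so it contains some $s_\beta$ with $\beta\unrhd\tau$. Hence $\varepsilon,\eta\in\operatorname{Supp}(s_\alpha h_\tau)$.

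A product of $g-r$ ordinary and $r$ supersingular elliptic curves, suitably polarised, gives a point $x$ of $\mathcal A$ with invariants $\alpha,\tau$. It lies on $\mathcal Z_{\alpha\cup\tau}$ by Theorem 4.3. Apply Lemma 3.5 with $f=g-r$. The resulting point $y$ has the same $\kappa$ as $x$, and the same $\alpha$ by Lemma 3.4(2), hence the same $\tau$. Its closure has codimension $r$ and lies in $\mathcal Z_\varepsilon\cap\mathcal Z_\eta$. ∎

## 5. The special fibres of the stacks $\mathcal A^\delta$

We now prove Theorem 1.4. Given $\varepsilon$, put $D=\operatorname{diag}(p^{\varepsilon_1},\dots,p^{\varepsilon_g})$. For an alternating matrix $A=(a_{ij})$ over $\mathbf Z_p$, put
$$J(A)=\begin{pmatrix}A&D\\-D&0\end{pmatrix}.$$
The cokernel of $J(A)$ is an extension of $A_\varepsilon$ by $A_\varepsilon$, whose class is given by the residues $a_{ij}\bmod p^{\varepsilon_j}$ for $i<j$. We define
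$$m(\delta,\varepsilon)=\#\Bigl\{(a_{ij})\in\prod_{i<j}\mathbf Z/p^{\varepsilon_j}\ :\ \operatorname{coker}J(A)\cong A_\delta^2\Bigr\}.$$

**Proposition 5.1.** *For partitions $\delta,\varepsilon$ with at most $g$ parts, the following are equivalent.*

1. *$m(\delta,\varepsilon)\ne0$.*
2. *A symplectic module of type $\delta$ has a Lagrangian subgroup isomorphic to $A_\varepsilon$.*
3. *$c^\delta_{\varepsilon^{\mathrm o}\varepsilon^{\mathrm e}}\ne0$.*
4. *$c^\delta_{\beta\gamma}\neq0$ for some decomposition $\varepsilon=\beta\cup\gamma$.*

*Proof.* Let $\Lambda$ be the lattice with basis $x_1,\dots,x_g,y_1,\dots,y_g$ and Gram matrix $J(A)$. In the symplectic module $\Lambda^\vee/\Lambda\cong\operatorname{coker}J(A)$, the elements $p^{-\varepsilon_i}y_i$ generate a Lagrangian subgroup isomorphic to $A_\varepsilon$. So (1) implies (2). Clearly (3) implies (4).

Assume (4), and split the indices into those of $\beta$ and those of $\gamma$. Take $a_{ij}=0$ when $i$ and $j$ are on the same side. Then $\langle x_\beta,y_\gamma\rangle$ and $\langle x_\gamma,y_\beta\rangle$ are isotropic, and they are paired by the matrix
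$$\begin{pmatrix}A_{\beta\gamma}&D_\beta\\-D_\gamma&0\end{pmatrix},$$
in which the block $A_{\beta\gamma}$ is arbitrary. By the Green–Klein theorem we can arrange that this matrix has cokernel $A_\delta$. This gives (1).

It remains to show that (2) implies (3). For $I=\{i_1<\dots<i_r\}$ put $\pi(I)=(i_r-r,\dots,i_1-1)$. Call a triple $(I,J,K)$ of $r$-element sets a *Horn triple* if $c^{\pi(K)}_{\pi(I)\pi(J)}\ne0$. We use two theorems.

- (Klyachko, Knutson–Tao; see [Ful].) Let $\beta,\gamma,\eta$ have at most $n$ parts, with $|\eta|=|\beta|+|\gamma|$. Then $c^\eta_{\beta\gamma}\ne0$ if and only if $\sum_K\eta_k\le\sum_I\beta_i+\sum_J\gamma_j$ for all Horn triples in $\{1,\dots,n\}$.
- ([FFLP]; see also [CJ].) If $(I,J,K)$ is a Horn triple, then so is $(E,E,K')$, where $E=(2I-1)\cup2J$ and $K'=(2K-1)\cup2K$.

The quotient of a symplectic module by a Lagrangian is dual to that Lagrangian. So (2) gives $c^{\delta\cup\delta}_{\varepsilon\varepsilon}\ne0$. For a Horn triple $(I,J,K)$ in $\{1,\dots,g\}$, the inequality attached to $(E,E,K')$ reads
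$$2\sum_{k\in K}\delta_k\le2\Bigl(\sum_{i\in I}\varepsilon_{2i-1}+\sum_{j\in J}\varepsilon_{2j}\Bigr).$$
These are exactly the inequalities required for (3). ∎

**Proposition 5.2.** *Let $x\in\mathcal A(k)$ be ordinary with $\alpha(x)=\varepsilon$. The quotient of the universal deformation ring of $x$ defined by $\mathcal A^\delta$ is a power series ring in $g(g+1)/2$ variables over a finite flat $W$-algebra of rank $m(\delta,\varepsilon)$.*

*Proof.* Write $x=(X,\lambda)$, $T=T_pX$ and $T'=T_pX^t$. By [Kat, Thm. 2.1], deformations of $X$ correspond to bilinear maps $q:T\times T'\to\widehat{\mathbf G}_m$, and $\lambda$ lifts if and only if $q(v,\lambda w)=q(w,\lambda v)$ for all $v,w\in T$.

Choose bases $x_i$ of $T$ and $x_i'$ of $T'$ with $\lambda x_i=p^{\varepsilon_i}x'_i$. Put $q_{ij}=q(x_i,x'_j)$, and for $i<j$ put
$$z_{ij}=q_{ij}\,q_{ji}^{-p^{\varepsilon_i-\varepsilon_j}}.$$
The $z_{ij}$ and the $q_{ji}$ with $i\le j$ form a system of coordinates, and the equations become $z_{ij}^{p^{\varepsilon_j}}=1$. So the deformation space of $x$ is
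$$\widehat{\mathbf G}_m^{\,g(g+1)/2}\times\prod_{i<j}\mu_{p^{\varepsilon_j}}.$$

The type is locally constant in characteristic zero, so it depends only on $z$. To compute it we may take $q_{ji}=1$ for $i\le j$. Choose compatible roots of unity, so as to identify $\mu_{p^\infty}$ with $\mathbf Q_p/\mathbf Z_p$ on the geometric generic fibre, and write $z_{ij}=a_{ij}/p^{\varepsilon_j}$.

The $p$-divisible group with parameter $q$ is the pushout of $T\to T\otimes\mathbf Q_p$ along $q:T\to\operatorname{Hom}(T',\mu_{p^\infty})$. As $q$ is torsion, this group is quasi-isogenous to that of the canonical lift, by a quasi-isogeny reducing to the identity. By rigidity, the quasi-isogeny respects the polarisations.

The Tate module of the generic fibre of the canonical lift is $T\oplus\operatorname{Hom}(T',\mathbf Z_p)$. Let $y_j$ be the basis dual to $x'_j$, with its sign chosen so that the Gram matrix is $J(0)$. The Tate module of our lift is then the lattice spanned by the $y_j$ and the vectors
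$$x_i\pm\sum_{j>i}p^{-\varepsilon_j}a_{ij}y_j,$$
with one overall sign. Its Gram matrix is $J(\mp A)$. Hence exactly $m(\delta,\varepsilon)$ of the geometric points $z$ have type $\delta$. Their scheme-theoretic closure in $\prod\mu_{p^{\varepsilon_j}}$ is finite and flat of that degree over $W$, and the proposition follows. ∎

*Proof of Theorem 1.4.* By flatness, $\mathcal A^\delta_{\mathbf F_p}$ is equidimensional of dimension $g(g+1)/2$. By Theorem 3.1(1), its support is a union of irreducible components of $\mathcal A_{\mathbf F_p}$, and each of these is generically ordinary. At an ordinary point with $\alpha=\varepsilon$, Proposition 5.2 shows that the deformation ring modulo $p$ is a power series ring over an Artin ring of length $m(\delta,\varepsilon)$. This is therefore the multiplicity along $\mathcal Z_\varepsilon$. The last assertion is Proposition 5.1. ∎

**Corollary 5.3.** *Suppose that $p>2$. Then $\mathcal A^\delta_{\mathbf F_p}$ is generically reduced if and only if $\delta_1-\delta_g\le1$.*

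*Proof.* An extension of finite abelian groups splits if and only if its middle term is isomorphic to the direct sum of the outer terms. So $\operatorname{coker}J(A)\cong A_\varepsilon^2$ exactly when the residues of $A$ vanish. Hence $m(\delta,\delta)=1$. For $\varepsilon\ne\delta$, the involution $A\mapsto-A$ shows that $m(\delta,\varepsilon)$ is even.

By Proposition 5.1, $m(\delta,\varepsilon)\ne0$ implies $\delta\unrhd\varepsilon$. If $\delta_1-\delta_g\le1$, this forces $\varepsilon=\delta$. Otherwise let $\varepsilon=\beta\cup\gamma$, where $\beta$ has parts $\delta_1-1,\delta_2,\dots,\delta_{g-1}$ and $\gamma=(\delta_g+1)$. By Pieri's rule $A_{(\delta_1,\delta_g)}$ is an extension of $\mathbf Z/p^{\delta_1-1}$ by $\mathbf Z/p^{\delta_g+1}$. So $c^\delta_{\beta\gamma}\ne0$, and $m(\delta,\varepsilon)\geq2$. ∎

## 6. Lifts of prescribed type

We now combine the two preceding sections. What remains is the following statement about finite abelian groups.

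**Lemma 6.1.** *Suppose that $\ell(\alpha)+\ell(\tau)\le g$. Then $\delta\in\operatorname{Supp}(s_{\alpha^{\mathrm o}}s_{\alpha^{\mathrm e}}h_\tau)$ if and only if $m(\delta,\varepsilon)\ne0$ for some $\varepsilon\in\operatorname{Supp}(s_\alpha h_\tau)$.*

*Proof.* All partitions in either support have at most $g$ parts.

Suppose that $\delta\in\operatorname{Supp}(s_{\alpha^{\mathrm o}}s_{\alpha^{\mathrm e}}h_\tau)$. Choose $\beta\in\operatorname{Supp}(s_{\alpha^{\mathrm o}}h_\tau)$ with $c^\delta_{\beta\alpha^{\mathrm e}}\ne0$, and put $\varepsilon=\beta\cup\alpha^{\mathrm e}$. Then $m(\delta,\varepsilon)\ne0$ by Proposition 5.1. The group $A_\beta$ has a subgroup with quotient $A_{\alpha^{\mathrm o}}$ which is filtered by the groups $\mathbf Z/p^{\tau_i}$. The quotient of $A_\varepsilon=A_\beta\oplus A_{\alpha^{\mathrm e}}$ by the same subgroup is $A_\alpha$. So $\varepsilon\in\operatorname{Supp}(s_\alpha h_\tau)$.

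Conversely, suppose that $\varepsilon\in\operatorname{Supp}(s_\alpha h_\tau)$ and $m(\delta,\varepsilon)\ne0$. By Proposition 5.1 there is a symplectic module $H$ of type $\delta$ with a Lagrangian $L\cong A_\varepsilon$. Choose a filtration
$$0=L_0\subset L_1\subset\dots\subset L_r\subset L,\qquad L_i/L_{i-1}\cong\mathbf Z/p^{\tau_i},\qquad L/L_r\cong A_\alpha.$$
Let $\delta^i$ be the type of the symplectic module $H_i=L_i^\perp/L_i$, so that $\delta^0=\delta$.

One obtains $H_i$ from $H_{i-1}$ by passing to a subgroup with cyclic quotient, and then dividing by a cyclic subgroup. By Pieri's rule, each column of $\delta^{i-1}\cup\delta^{i-1}$ is longer than the corresponding column of $\delta^i\cup\delta^i$ by $0$, $1$ or $2$. These column lengths are twice those of $\delta^{i-1}$ and $\delta^i$. So $\delta^{i-1}/\delta^i$ is a horizontal strip, and its size is $\tau_i$. Therefore $\delta\in\operatorname{Supp}(s_{\delta^r}h_\tau)$.

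Finally, $L/L_r$ is a Lagrangian of $H_r$, so $\delta^r\in\operatorname{Supp}(s_{\alpha^{\mathrm o}}s_{\alpha^{\mathrm e}})$ by Proposition 5.1. ∎

*Proof of Theorem 1.2(2).* The point $x=(X,\lambda)$ has a lift of type $\delta$ if and only if it lies on $\mathcal A^\delta_{\mathbf F_p}$. By Theorem 1.4, this holds if and only if $x\in\mathcal Z_\varepsilon$ for some $\varepsilon$ with $m(\delta,\varepsilon)\ne0$. Now apply Theorem 1.2(1) and Lemma 6.1. ∎

*Proof of Corollary 1.3.* A product of Schur functions contains a one-row partition if and only if every factor has at most one row. So $(v_p(d))\in\operatorname{Supp}(s_{\alpha^{\mathrm o}}s_{\alpha^{\mathrm e}}h_\tau)$ if and only if $\ell(\alpha)\le2$. The prime-to-$p$ part of $(\ker\lambda)(k)$ is generated by two elements if and only if the prime-to-$p$ type has the form $(1,\dots,1,d')$. This proves the first assertion. The second is the case $\alpha=\varnothing$ of Theorem 1.2(2). ∎

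## Appendix A. Two lemmas on alternating lattices

Let $M$ be a finite free $W$-module with an alternating form $\psi$ that is nondegenerate on $M[1/p]$. Let $\psi_0=p^{-a}\psi$, where $\psi(M,M)=p^aW$. If $\psi_0(e,f)=1$, then the plane $P=\langle e,f\rangle$ satisfies $M=P\oplus P^\perp$.

**Lemma A.1.** *If $pM\subset L\subset M$ is a submodule, then $M$ is an orthogonal sum of planes $P_i$ with $L=\bigoplus(L\cap P_i)$.*

*Proof.* By induction it suffices to find $e,f$ with $\psi_0(e,f)=1$ such that the orthogonal projection
$$v\mapsto\psi_0(v,f)e-\psi_0(v,e)f$$
preserves $L$. If $\psi_0(L,L)=W$, take $e,f\in L$. If $\psi_0(L,L)\subset pW$ and $\psi_0(L,M)=W$, take $e\in L$. If $\psi_0(L,M)\subset pW$, any pair will do. ∎

**Lemma A.2.** *For every automorphism $u$ of $(M,\psi)$ there is an automorphism $u_t$ of $(M,\psi)\otimes_WW(k[t])$ with $u_0=1$ and $u_1=u$.*

*Proof.* The automorphisms with this property form a group. It contains the transvections $x\mapsto x+c\,\psi_0(v,x)v$ for $v\in M$ and $c\in W$, as one sees by replacing $c$ with $[t]c$. By induction on the rank, it is enough to show that products of transvections act transitively on pairs $(e,f)$ with $\psi_0(e,f)=1$.

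Let $(e',f')$ be a second such pair. If $\psi_0(e,e')$ is a unit, a transvection with $v=e'-e$ sends $e$ to $e'$. In general we pass through a vector that pairs to a unit with both $e$ and $e'$. So we may assume that $e=e'$. If $\psi_0(f,f')$ is a unit, a transvection with $v=f'-f$ fixes $e$ and sends $f$ to $f'$. Otherwise we pass through $f+e$. ∎
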